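# A Quasi-Polynomial Exact Algorithm for Minimum-Distance Subsets and Size-Constrained Cuts in Euclidean Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A basic task in clustering and facility location is to choose $k$ out of $n$ points so that the sum of their pairwise Euclidean distances is as small as possible. Approximation schemes are known for problems of this type, but it has been open whether the exact problem is NP-hard in a fixed dimension, even in the plane. We give a deterministic algorithm that solves it with $n^{O(\log k)}$ real arithmetic operations in every fixed dimension. The bound does not depend on the ratio between the largest and smallest distances. Hence, apart from the usual difficulty of comparing sums of square roots, the problem is not NP-hard unless all of NP has quasi-polynomial algorithms. Arbitrary costs on the points are allowed, so the result also covers Euclidean maximum bisection and two-group clustering by energy distance. The main step shows that, at every accuracy, the nearly optimal solutions form only $n^{O(\log k)}$ tight classes.

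## 1. Introduction

Selecting a compact group of points is a fundamental problem in clustering, facility location and processor allocation. When compactness is measured by diameter or variance, polynomial algorithms in the plane have long been known [2, 5]. The sum of pairwise distances is harder to handle. An optimal group is then cut out by a level set of a sum of $k$ distance functions, and such level sets have no description of bounded size.

The problem is NP-hard in general metric spaces [12]. In fixed dimension its complexity has remained open; see [4] for the question and for an approximation scheme in the rectilinear metric. Euclidean maximum bisection is in a similar position. It is polynomial on the line [11] and has approximation schemes in every metric [7]. To our knowledge, no quasi-polynomial exact algorithm was known for either problem on arbitrary planar inputs.

We give such an algorithm in every fixed dimension (Theorem 3.1). It keeps a list of candidate solutions and proceeds from large distances to small ones. At each scale it tries small corrections to every candidate, sorts the points by their corrected scores, and discards results that are poor or redundant. The list stays short because nearly optimal solutions fall into few classes (Theorem 4.6). This answers the NP-hardness question in the negative, in the precise sense of Corollary 3.2. We do not obtain a polynomial algorithm.

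The paper is organized as follows. Section 2 formulates the problem and recalls two tools. Section 3 describes the algorithm, and Section 4 states the structural results behind it. Section 5 gives applications, Section 6 discusses efficiency and related work, and Section 7 concludes. Pseudocode and proofs are in the appendices.

Throughout, the dimension $d$ is fixed and $|\cdot|$ is the Euclidean norm. The letter $C$ and all implied constants depend only on $d$ and on any displayed parameters, and may change from line to line. We write $\mathbf 1_S$ for the indicator vector of $S$. The integer $C_0\ge1$ depends only on $d$ and is large enough for Lemmas 4.2 and 4.5.

## 2. Review of the Problem: Formulation and Two Tools

Section 2.1 sets up the problem and the terminology. Section 2.2 states the two known results that we use.

### 2.1 Formulation

The input consists of distinct points $x_1,\dots,x_n\in\mathbb R^d$, real costs $c_1,\dots,c_n$, and an integer $2\le k\le n$. Over all $k$-element sets $S\subseteq\{1,\dots,n\}$, we minimize
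$$F(S)=\sum_{\{i,j\}\subseteq S}|x_i-x_j|+\sum_{i\in S}c_i .$$
Let $F^*$ be the minimum. A $k$-set is *$\epsilon$-optimal* if $F(S)\le F^*+\epsilon$. We identify each index with its point.

For $u,v\in\mathbb R^n$, define
$$U_u(x)=\sum_j u_j|x-x_j|,\qquad \langle u,v\rangle=-\sum_{i,j}u_iv_j|x_i-x_j|,\qquad g_S(i)=c_i+U_{\mathbf 1_S}(x_i).$$
For a function $f$ on the points, write $f\cdot u=\sum_i u_if(x_i)$.

An *exchange* of size $m$ is a vector $z=\mathbf 1_B-\mathbf 1_A$, where $A$ and $B$ are disjoint and $|A|=|B|=m$. Its *points* are those of $A\cup B$, and its *diameter* is the diameter of that set (zero if it is empty). A *sub-exchange* of $z$ is an exchange $\mathbf 1_{B'}-\mathbf 1_{A'}$ with $A'\subseteq A$ and $B'\subseteq B$.

For any two $k$-sets, $z=\mathbf 1_T-\mathbf 1_S$ is an exchange of size at most $k$. Expanding $F$ gives
$$F(T)-F(S)=g_S\cdot z-\tfrac12\langle z,z\rangle. \tag{2.1}$$

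An exchange $w$ of size one and diameter $\ell$ is called a *dipole* of length $\ell$. By the triangle inequality,
$$|U_w(x)-U_w(y)|\le 2\min\{|x-y|,\ell\}\le 2\sqrt{\ell\,|x-y|}. \tag{2.2}$$

**Definition 2.1.** Let $L,p\ge0$ and $\epsilon,\gamma>0$.

1. A function $f$ on $\mathbb R^d$ is *$(L,\epsilon)$-regular* if, for all $x,y$,
$$|f(x)-f(y)|\le L|x-y|+\sqrt{\epsilon|x-y|}.$$
2. An exchange is *$(p,\epsilon)$-localized* if there is an input point $o$ such that, for all $r>0$,
$$N(r)\le p+\sqrt{\epsilon/r}.$$
Here $N(r)$ counts the points of the exchange at distance greater than $r$ from $o$.
3. A vector $u\in\mathbb R^n$ is *$\gamma$-accurate* for $S$ if $U_{\mathbf 1_S-u}$ is $(0,\gamma)$-regular.

### 2.2 Projections and Sampling

The first tool is the classical formula expressing length as an average over projections. It is stated with its constant in Huang and Huo [10, Lemma B.1].

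**Lemma 2.2.** Let $\sigma$ be the uniform probability measure on the unit sphere, and let $a_d=\sqrt\pi\,\Gamma(\frac{d+1}2)/\Gamma(\frac d2)$. Then $|x|=a_d\int|\xi\cdot x|\,d\sigma(\xi)$ for every $x\in\mathbb R^d$.

The second tool is the sampling theorem of Vapnik and Chervonenkis for half-spaces.

**Theorem 2.3** ([14]). Let $\theta>0$. Every finite nonempty set $Y\subset\mathbb R^d$ admits a multiset $Y'$ of at most $C(\theta)$ of its points such that, for every open half-space $H$,
$$\left|\frac{|Y\cap H|}{|Y|}-\frac{|Y'\cap H|}{|Y'|}\right|\le\theta .$$

## 3. An Exact Method for Arbitrary Point Sets

Section 3.1 shows how to improve an estimate of an optimal set. Section 3.2 combines this with a pruning rule.

### 3.1 Improving an Estimate by Sorting

Given $u\in\mathbb R^n$ and $\gamma>0$, compute the scores $c_i+U_u(x_i)$, each with error at most $\gamma/k$. Let $\operatorname{Sel}(u,\gamma)$ be a set of $k$ points with the smallest computed scores.

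Lemma 4.1 supplies families of correction vectors $\mathcal V(p,\epsilon,\eta)$. Using them, put
$$\operatorname{Ref}(u,\gamma)=\Big\{\mathbf 1_{\operatorname{Sel}(u,\gamma)}+v:\ v\in\mathcal V\big(0,\,4C_0\gamma,\,\tfrac1{8C_0}\big)\Big\}.$$
This family has polynomial size. If $u$ is $\gamma$-accurate for an optimal set, then some member is $\gamma/2$-accurate for that set (Lemma 4.3).

### 3.2 Keeping the List Short

Let $r_1>\dots>r_M$ be the distinct pairwise distances, and set $r_{M+1}=0$. Choose numbers $\rho_t$ with $\rho_t\le r_t\le2\rho_t$, rational if the input is rational. Let $\mathcal L_1$ consist of one arbitrary $k$-set. For $t=1,\dots,M$, we do the following.

1. Set $\epsilon=\rho_t/(16C_0)$, $\gamma=32k^2\rho_t$ and $\mathcal U=\{\mathbf 1_T:T\in\mathcal L_t\}$.
2. While $\gamma>\epsilon/(64C_0k^2)$, replace $\mathcal U$ by $\bigcup_{u\in\mathcal U}\operatorname{Ref}(u,\gamma)$ and then halve $\gamma$.
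3. Form the sets $\operatorname{Sel}(u,\gamma)$ for $u\in\mathcal U$, and compute their $F$-values with error at most $\epsilon/8$. Discard those whose computed value exceeds the smallest one by more than $\epsilon/2$.
4. Let $\mathcal L_{t+1}$ be a maximal subfamily of the remaining sets in which the exchange between any two members has diameter at least $r_t$.

**Theorem 3.1.** The list $\mathcal L_{M+1}$ has $n^{O(\log k)}$ members and contains every optimal $k$-set.

- On a real RAM with square roots, this list and an optimal set are found with $n^{O(\log k)}$ operations.
- For rational input of bit length $b$, the list is found by a Turing machine in time $n^{O(\log k)}b^{O(1)}$. Here the costs need not be rational, provided they can be computed to any given number of bits in polynomial time.

Evaluating $F$ on the list gives the following consequence.

**Corollary 3.2.** Given a rational instance, a rational $\tau$, and an integer $q$ in unary, one can distinguish $F^*\le\tau$ from $F^*\ge\tau+2^{-q}$ in time $2^{O(\log^2 b)}$, where $b$ is the total input length. This problem is therefore not NP-hard unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{O(\log^2 b)})$. The exact question $F^*\le\tau$ is decidable in the same time with an oracle that compares a sum of square roots with a rational number.

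## 4. Theoretical Properties

Section 4.1 constructs the correction vectors. Section 4.2 analyzes sorting, and Section 4.3 counts the nearly optimal sets. All proofs are in Appendix B.

### 4.1 Approximating a Localized Exchange

A localized exchange may involve many points at many scales. Nevertheless, $O(\log n)$ bits describe the function $U_z$ to any fixed relative accuracy.

**Lemma 4.1.** For $p\ge0$, $\epsilon>0$ and $0<\eta\le1$, there is a family $\mathcal V(p,\epsilon,\eta)$ of at most $n^{C(\eta)}$ vectors with the following property. For every $(p,\epsilon)$-localized exchange $z$, some $v$ in the family makes $U_{z-v}$ an $(\eta p,\eta\epsilon)$-regular function. For $p=0$ and fixed $\eta$, the family can be listed in polynomial time.

### 4.2 Properties of the Sorting Step

Call an exchange $z$ *$(L,\epsilon)$-controlled* if there is an $(L,\epsilon)$-regular function $f$ such that
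$$\langle w,w\rangle\le f\cdot w+\epsilon\qquad\text{for every sub-exchange $w$ of $z$.} \tag{4.1}$$
This condition prevents large parts of $A$ and $B$ from being far apart.

**Lemma 4.2.** Every $(0,\epsilon)$-controlled exchange is $(0,C_0\epsilon)$-localized.

Sorting with an accurate estimate produces a controlled exchange. This gives the guarantee announced in Section 3.1.

**Lemma 4.3.** Let $S$ be optimal, let $u$ be $\gamma$-accurate for $S$, and let $T=\operatorname{Sel}(u,\gamma)$. Then:

1. $\mathbf 1_S-\mathbf 1_T$ is $(0,4C_0\gamma)$-localized and has diameter at most $8C_0\gamma$;
2. $F(T)\le F^*+16C_0k^2\gamma$;
3. $\operatorname{Ref}(u,\gamma)$ contains a vector that is $\gamma/2$-accurate for $S$.

### 4.3 Properties of Nearly Optimal Sets

When $L>0$, condition (4.1) only bounds the number of exchanged points at each scale separately. To control all scales together, we use that both sets are nearly optimal.

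**Lemma 4.4.** Let $S$ and $T$ be $\epsilon$-optimal, and let $z=\mathbf 1_T-\mathbf 1_S$. Then $\langle w,z-w\rangle\ge-2\epsilon$ for every sub-exchange $w$ of $z$.

The next lemma is the main geometric step. Roughly, two nearly optimal sets can differ in many points only if their distance sums differ by a function with a large Lipschitz constant.

**Lemma 4.5.** In the setting of Lemma 4.4, if $U_z$ is $(L,\epsilon)$-regular, then $z$ is $(C_0L,C_0\epsilon)$-localized.

Alternating Lemmas 4.1 and 4.5 halves $p$ each time and leaves the other parameter unchanged. After $O(\log k)$ rounds we obtain the following.

**Theorem 4.6.** For every $\epsilon>0$, the $\epsilon$-optimal $k$-sets can be partitioned into $n^{O(\log k)}$ classes so that the exchange between two members of the same class has diameter at most $8C_0\epsilon$.

## 5. Applications

Write $W(S)$ for the sum of the pairwise distances in $S$, and let $D_i=\sum_j|x_i-x_j|$. Running times in this section refer to the real RAM.

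### 5.1 Subsets of Minimum Average Distance

This is the case $c_i=0$. Here the quasi-polynomial factor depends on $k$ alone.

**Corollary 5.1.** A $k$-set minimizing $W$ can be found in time $O(n^2\log n)+k^{O(\log k)}n$.

### 5.2 Cuts with Prescribed Sizes

The total length of the segments joining $S$ to its complement is
$$\operatorname{cut}(S)=\sum_{i\in S}D_i-2W(S).$$
This equals $-2F(S)$ when $c_i=-D_i/2$. Hence Euclidean maximum bisection is solvable in time $n^{O(\log n)}$ in fixed dimension. The same holds for maximum cut with any prescribed side sizes, and for the equivalent problem of min-sum clustering into two groups of prescribed sizes.

### 5.3 Clustering by Energy Distance

For $|S|=k<n$, the energy distance between the two groups [13] is
$$\frac{2\operatorname{cut}(S)}{k(n-k)}-\frac{2W(S)}{k^2}-\frac{2W(S^c)}{(n-k)^2}.$$
Using $W(S^c)=W(\{1,\dots,n\})-\sum_{i\in S}D_i+W(S)$, this becomes $-2\big(\frac1k+\frac1{n-k}\big)^2W(S)$ plus an affine function of $\mathbf 1_S$. Maximizing it is therefore an instance of our problem. Trying every $k$ gives the best split in time $n^{O(\log n)}$, under any positive weighting by the group sizes.

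## 6. Discussions

### 6.1 On the Computational Efficiency

The exponent $\log k$ has two sources: the rounds in the proof of Theorem 4.6, and the refinements between two pruning steps. Each round or refinement costs a polynomial factor. The constants grow quickly with $d$, so the algorithm is of theoretical interest, and we report no experiments. We do not know whether the number of classes in Theorem 4.6 is polynomial.

### 6.2 Connections with Existing Literature

The closest exact results are the polynomial algorithms for cuts and bisections on the line [11] and for planar subsets of minimum diameter or variance [2, 5]. The reduction to nearest neighbors in Corollary 5.1 follows an idea of Eppstein and Erickson [5]. Minimum-weight cliques with both vertex and edge weights were studied in [6]. Euclidean maximum cut is NP-hard when the dimension is part of the input [1].

Guessing a sample and classifying the remaining points by estimated scores underlies the approximation schemes in [3, 7, 8]. Here such guesses are repeated at successively finer scales. Lemma 4.4 is an uncrossing argument of the kind familiar from submodular minimization. The kernel in the proof of Lemma 4.5 is, up to a constant, the covariance of Lévy's Brownian motion [9].

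## 7. Conclusion

In every fixed dimension, all $k$-subsets minimizing the sum of pairwise distances plus arbitrary point costs can be listed in quasi-polynomial time. Subject to the arithmetic qualification in Corollary 3.2, this rules out NP-hardness for minimum average distance subsets unless NP has quasi-polynomial algorithms. The same reasoning applies to Euclidean maximum bisection. Whether polynomial time suffices remains open.

## Appendix A. Algorithm

```
Input:  points x_1,...,x_n; costs c_1,...,c_n; size k
Output: a list containing every optimal k-set

L := { one arbitrary k-set }
for each distinct pairwise distance r, in decreasing order:
    choose rho with rho <= r <= 2 rho
    eps := rho / (16 C0);   gamma := 32 k^2 rho
    U := indicator vectors of the sets in L
    while gamma > eps / (64 C0 k^2):
        U := union of Ref(u, gamma) over u in U
        gamma := gamma / 2
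    L := { Sel(u, gamma) : u in U }
    evaluate F on L to within eps/8
    delete sets whose value exceeds the minimum by more than eps/2
    greedily keep a maximal subfamily with all exchange diameters >= r
return L
```

## Appendix B. Proofs

### B.1 Proof of Lemma 4.1

Put $\theta=\eta/52^2$. Let $z$ be $(p,\epsilon)$-localized with center $o$; there are $n$ choices for $o$. Write $z=z'+z''$, where $z'$ is the restriction of $z$ to its $\lfloor2p\rfloor$ points farthest from $o$, or to all its points if there are fewer.

If $N(r)\le2p$, then $z''$ has no point beyond distance $r$. Otherwise $N(r)<N(r)/2+\sqrt{\epsilon/r}$. In either case,
$$z''\text{ has at most }2\sqrt{\epsilon/r}\text{ points beyond distance }r. \tag{B.1}$$

*The part $z'$.* Apply Theorem 2.3 separately to the positive and negative points of $z'$. Weight each sample uniformly, so that it has the same total weight as the set it represents. This gives a vector $v'$, with at most $n^{C(\eta)}$ possible values. The vector $u=z'-v'$ has sum zero, and its sum over any open half-space is at most $2\theta p$ in absolute value.

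For a unit vector $\xi$, the function $t\mapsto\sum_ju_j|t-\xi\cdot x_j|$ has derivative $2\sum_{\xi\cdot x_j<t}u_j$ almost everywhere. It is therefore $4\theta p$-Lipschitz. Lemma 2.2 now gives
$$|U_u(x)-U_u(y)|\le4\theta p\,a_d\int|\xi\cdot(x-y)|\,d\sigma(\xi)\le\eta p\,|x-y|. \tag{B.2}$$

*The part $z''$.* Let $R_j=4^{1-j}\epsilon$ and $J=\lceil\log_2(n/\theta)\rceil$. By (B.1), all points of $z''$ are within $R_0$ of $o$, and at most $2^{j+1}$ of them lie in the shell $R_{j+1}<|x-o|\le R_j$.

For $0\le j<J$, split the input points of shell $j$ into at most $G=C\theta^{-d}$ groups of diameter at most $\theta R_j$. Choose a representative in each group. These choices do not depend on $z$. Transform $z''$ into a vector $v''$ in three steps:

1. Move the weight of each group to its representative.
2. Round the weight at each representative in shell $j$ to the nearest multiple of $\theta2^j/G$, moving the difference to $o$.
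3. Move all weight within distance $R_J$ of $o$ to $o$.

Each representative has at most $4G/\theta+3$ possible weights. The weight at $o$ is determined because $v=v'+v''$ has sum zero. Thus $v$ has at most
$$n^{C(\eta)}(4G/\theta+3)^{GJ}\le n^{C'(\eta)}$$
possible values. For $p=0$ we have $v'=0$, and these values can be listed directly.

Let $s=|x-y|$. For $a>0$, summing two geometric series gives
$$\sum_{j\ge0}2^j\min\{s,aR_j\}=\sum_{j\ge0}\min\{2^js,\,4a\epsilon2^{-j}\}\le8\sqrt{a\epsilon s}.$$
By (2.2), the contributions of the three steps to $|U_{z''-v''}(x)-U_{z''-v''}(y)|$ are at most
$$4\sum_j2^j\min\{s,\theta R_j\},\qquad 2\theta\sum_j2^j\min\{s,R_j\},\qquad 2n\sqrt{R_Js}.$$
Their sum is at most $(32\sqrt\theta+16\theta+4\theta)\sqrt{\epsilon s}\le\sqrt{\eta\epsilon s}$. Together with (B.2), this proves the lemma. ∎

### B.2 Two Auxiliary Lemmas

Let $z=\mathbf 1_B-\mathbf 1_A$ be an $(L,\epsilon)$-controlled exchange of size $m\ge1$. Put
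$$h(r)=L+\sqrt{\epsilon/r}.$$

**Lemma B.1.** Let $K\ge1$. Suppose that $A_0\subseteq A$ and $B_0\subseteq B$ lie in a ball of radius $R$, and that the distance between the two sets is at least $R/K$. Then $\min\{|A_0|,|B_0|\}\le C(K)\,h(R)$.

*Proof.* Assume that both sets are nonempty. Cover the ball by $C(K)$ sets of diameter at most $R/(2K)$. We can then choose subsets of $A_0$ and $B_0$, each of diameter at most $R/(2K)$, with a common size $a\ge\min\{|A_0|,|B_0|\}/C(K)$. The corresponding sub-exchange $w$ satisfies
$$\langle w,w\rangle\ge\frac{2a^2R}{K}-\frac{2a^2R}{2K}=\frac{a^2R}{K}.$$
Pairing its positive and negative points gives $f\cdot w\le2aRh(R)$. Also $\epsilon\le Rh(R)^2$. Hence (4.1) yields $a^2\le K\big(2ah(R)+h(R)^2\big)$, and so $a\le3Kh(R)$. ∎

Among the closed balls that are centered at input points and contain at least $3m/2$ points of $z$, choose one of least radius. Call it the *core*, and denote its center by $o$ and its radius by $r_0$. The input points are distinct, so $r_0>0$.

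From now on, $N(r)$ is measured from this center. We have $N(r_0)\le m/2$, so the core contains at least $m/2$ points of each of $A$ and $B$.

**Lemma B.2.** If $N(Kr_0)\le m/4$ for some $K\ge1$, then $m\le C(K)\,h(r_0)$.

*Proof.* Choose $A_1\subseteq A$ and $B_1\subseteq B$ in the core, each of diameter at most $r_0/10$ and size at least $m/C$. If their distance is at least $r_0/10$, apply Lemma B.1.

Otherwise $A_1\cup B_1$ lies within $3r_0/10$ of a point $y\in A_1$. By minimality of $r_0$, more than $m/2$ points of $z$ are farther than $r_0/2$ from $y$. At least $m/4$ of these are within $Kr_0$ of $o$, and at least $m/8$ of those belong to the same one of the sets $A$ and $B$.

These points are at distance at least $r_0/5$ from $A_1\cup B_1$. Apply Lemma B.1, with $R=Kr_0$, to them and to whichever of $A_1,B_1$ has the opposite sign. ∎

### B.3 Proof of Lemma 4.2

The empty exchange is trivial, so let $m\ge1$. Here $h(r)=\sqrt{\epsilon/r}$.

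Let $R\ge2r_0$. The shell $R<|x-o|\le2R$ contains at most $m/2$ points of $B$. They are at distance at least $R/2$ from the points of $A$ in the core, of which there are at least $m/2$. By Lemma B.1, the shell contains at most $Ch(R)$ points of $B$. The same holds for $A$. Summing over the shells at radii $R,2R,4R,\dots$ gives
$$N(R)\le C\sqrt{\epsilon/R}\qquad(R\ge2r_0).$$

If $N(2r_0)>m/4$, this implies $m\le Ch(r_0)$. Otherwise Lemma B.2 gives the same bound. For $R<2r_0$, we conclude that $N(R)\le2m\le C\sqrt{\epsilon/R}$. ∎

### B.4 Proof of Lemma 4.3

Put $z=\mathbf 1_T-\mathbf 1_S$, $\tilde g(i)=c_i+U_u(x_i)$ and $f=U_{\mathbf 1_S-u}$. Then $g_S=\tilde g+f$, and $f$ is $(0,\gamma)$-regular.

For $b\in T\setminus S$ and $a\in S\setminus T$, the selection rule gives $\tilde g(b)\le\tilde g(a)+2\gamma/k$. Let $w$ be a sub-exchange of $z$. Since $S$ is optimal, (2.1) gives
$$\tfrac12\langle w,w\rangle\le g_S\cdot w\le f\cdot w+2\gamma. \tag{B.3}$$
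Thus $z$ is $(0,4\gamma)$-controlled, with the function $2f$. By Lemma 4.2, it is $(0,4C_0\gamma)$-localized.

For $r>4C_0\gamma$ we have $N(r)<1$, and hence $N(r)=0$. The diameter of $z$ is therefore at most $8C_0\gamma$. This proves part 1.

The diameter bound, together with (2.1) and (B.3), gives
$$F(T)-F^*\le k\sqrt{8C_0}\,\gamma+2\gamma+8C_0k^2\gamma\le16C_0k^2\gamma .$$
This proves part 2. Part 3 follows by applying Lemma 4.1 to $\mathbf 1_S-\mathbf 1_T$. ∎

### B.5 Proof of Lemma 4.4

Both $\mathbf 1_S+w$ and $\mathbf 1_T-w$ are indicators of $k$-sets. Call these sets $S'$ and $T'$. By (2.1),
$$F(S')+F(T')-F(S)-F(T)=(g_S-g_T)\cdot w-\langle w,w\rangle=\langle w,z-w\rangle .$$
The left side is at least $-2\epsilon$. ∎

### B.6 Proof of Lemma 4.5

Write $z=\mathbf 1_B-\mathbf 1_A$, and assume that its size $m$ is positive. By Lemma 4.4,
$$\langle w,w\rangle\le-U_z\cdot w+2\epsilon$$
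for every sub-exchange $w$. So $z$ is $(L,2\epsilon)$-controlled. Lemma B.2 therefore applies with $h(r)=L+\sqrt{\epsilon/r}$, after a change of constants.

Place the origin at the center of the core, and define
$$\kappa(x,y)=|x|+|y|-|x-y|.$$
For sets, $\kappa(X,Y)$ denotes the sum over all pairs in $X\times Y$. We use three facts:

- $0\le\kappa(x,y)\le2\min\{|x|,|y|\}$.
- For fixed $x$ and $y$, the function $t\mapsto\kappa(tx,y)$ is nondecreasing for $t\ge0$.
- If $u$ and $v$ have sum zero, then $\langle u,v\rangle=\sum_{i,j}u_iv_j\kappa(x_i,x_j)$.

The first two follow from the triangle inequality, and the third from the definitions.

*Step 1: the interaction between $A$ and $B$ is small.* Let $A_{\rm out}$ and $B_{\rm out}$ be the parts of $A$ and $B$ outside the core. Choose $A'\subseteq A$ inside the core with $|A'|=|B_{\rm out}|$. This is possible because $|B_{\rm out}|\le m/2$.

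Put $w=\mathbf 1_{B_{\rm out}}-\mathbf 1_{A'}$. Expand $\langle w,z-w\rangle$ and drop all negative terms except those between $A_{\rm out}$ and $B_{\rm out}$. Lemma 4.4 gives
$$-2\epsilon\le\kappa(B_{\rm out},B\setminus B_{\rm out})+\kappa(A',A\setminus A')-\kappa(A_{\rm out},B_{\rm out}).$$
Every pair in the first two sums has a point in the core, so each of these sums is at most $2m^2r_0$. Every pair in $A\times B$ other than those in $A_{\rm out}\times B_{\rm out}$ also has a point in the core. Consequently,
$$\kappa(A,B)\le6m^2r_0+2\epsilon. \tag{B.4}$$

*Step 2: counting distant points.* Fix $R>0$, and suppose that $B$ has points of norm greater than $R$. Partition the unit sphere into $C$ sets of diameter at most $1$. Among these points of $B$, choose a subset $B'$, containing at least a $1/C$ fraction of them, whose directions lie in one part. Put $b=|B'|$.

Some $j\in B'$ satisfies $\kappa(x_j,A)\le\kappa(A,B)/b$. Let $y=Rx_j/|x_j|$. Monotonicity along rays gives
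$$\kappa(y,A)\le\kappa(A,B)/b .$$
For every $l\in B'$, it also gives
$$\kappa(y,x_l)\ge\kappa\big(y,Rx_l/|x_l|\big)\ge R .$$
Hence $\kappa(y,B)\ge bR$. On the other hand, regularity of $U_z$ gives
$$\kappa(y,B)-\kappa(y,A)=U_z(0)-U_z(y)\le R\,h(R).$$
Thus $b\le h(R)+\kappa(A,B)/(bR)$, which implies $b\le h(R)+\sqrt{\kappa(A,B)/R}$.

The same argument applies with $A$ and $B$ interchanged. By (B.4), there is $C_1=C_1(d)\ge1$ such that
$$N(R)\le C_1\Big(h(R)+m\sqrt{r_0/R}\Big)\qquad(R>0). \tag{B.5}$$

*Step 3: bounding $m$.* Take $K=(8C_1)^2$. By (B.5),
$$N(Kr_0)\le C_1h(r_0)+m/8 .$$
If $N(Kr_0)>m/4$, then $m\le8C_1h(r_0)$. Otherwise Lemma B.2 applies. In both cases $m\le Ch(r_0)$.

For $R\ge r_0$, it follows that $m\sqrt{r_0/R}\le Ch(R)$, so (B.5) gives $N(R)\le Ch(R)$. For $R<r_0$, we have $N(R)\le2m\le Ch(R)$. This is the required localization. ∎

### B.7 Proof of Theorem 4.6

Call a family of $\epsilon$-optimal sets *$p$-tight* if the exchange between any two members is $(p,C_0\epsilon)$-localized. The family of all $\epsilon$-optimal sets is $2k$-tight.

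Consider a nonempty $p$-tight family, and fix a member $T$. Put $\eta=1/(4C_0)$. For each member $S$, choose a vector $v(S)\in\mathcal V(p,C_0\epsilon,\eta)$ that approximates $\mathbf 1_S-\mathbf 1_T$ as in Lemma 4.1.

If $v(S)=v(S')$, then $U_{\mathbf 1_S-\mathbf 1_{S'}}$ is a difference of two $(\eta p,\eta C_0\epsilon)$-regular functions. It is therefore $(p/(2C_0),\epsilon)$-regular. By Lemma 4.5, the exchange $\mathbf 1_S-\mathbf 1_{S'}$ is $(p/2,C_0\epsilon)$-localized. Grouping the members by $v(S)$ thus splits the family into at most $n^C$ families that are $p/2$-tight.

After $\lceil\log_2(4k)\rceil$ rounds, we have $n^{O(\log k)}$ families that are $\frac12$-tight. For an exchange within one of them, $N(r)<1$ whenever $r>4C_0\epsilon$. Its diameter is therefore at most $8C_0\epsilon$. ∎

### B.8 Proof of Theorem 3.1

We prove two statements by induction on $t\le M$:

- $|\mathcal L_t|\le n^{C\log k}$, with $C$ independent of $t$.
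- For every optimal $S$, the indicator of some member of $\mathcal L_t$ is $32k^2\rho_t$-accurate for $S$.

By (2.2), if $w$ is a sum of at most $2k$ dipoles of length at most $r$, then $U_w$ is $(0,16k^2r)$-regular. Taking $r=r_1$ proves both statements for $t=1$.

Consider stage $t$. By part 3 of Lemma 4.3, the set $\mathcal U$ contains a $\gamma$-accurate vector for each optimal $S$ throughout step 2. At the end of that step, $\gamma\le\epsilon/(64C_0k^2)$. By parts 1 and 2 of the same lemma, step 3 then forms a set $T$ such that
$$F(T)\le F^*+\epsilon/4,\qquad \operatorname{diam}(\mathbf 1_S-\mathbf 1_T)\le8C_0\gamma<r_t .$$

The computed value of $T$ is at most $F^*+3\epsilon/8$, and every computed value is at least $F^*-\epsilon/8$. So $T$ survives step 3. Moreover, every survivor has true value at most
$$F^*+\tfrac{3\epsilon}8+\tfrac\epsilon2+\tfrac\epsilon8=F^*+\epsilon .$$
Since $8C_0\epsilon<r_t$, step 4 keeps at most one set from each class of Theorem 4.6. This bounds $|\mathcal L_{t+1}|$.

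By maximality, some $T'\in\mathcal L_{t+1}$ satisfies $\operatorname{diam}(\mathbf 1_T-\mathbf 1_{T'})<r_t$. The diameter of an exchange is either zero or one of the pairwise distances. Hence both $\mathbf 1_S-\mathbf 1_T$ and $\mathbf 1_T-\mathbf 1_{T'}$ have diameter at most $r_{t+1}$.

If $t<M$, it follows that $\mathbf 1_S-\mathbf 1_{T'}$ is a sum of at most $2k$ dipoles of length at most $r_{t+1}$. Thus $\mathbf 1_{T'}$ is $32k^2\rho_{t+1}$-accurate for $S$, which completes the induction. If $t=M$, both exchanges are empty, so $S=T'\in\mathcal L_{M+1}$.

Step 2 runs $O(\log k)$ times, and each run multiplies the size of $\mathcal U$ by at most $n^C$. Each stage therefore takes $n^{O(\log k)}$ operations, and there are fewer than $n^2$ stages. On a real RAM, evaluating $F$ on the final list identifies the optimal sets.

For rational input, all geometric tests compare squared distances with rational numbers and can be done exactly. The vectors in $\mathcal U$ have rational entries of polynomial bit length. Scores and objective values are needed only to the stated tolerances, which require polynomially many bits. This gives the Turing machine bound. ∎

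### B.9 Proof of Corollary 5.1

Let $S$ be optimal and let $x\in S$. Every point of $S$ is within $F^*$ of $x$, and $F^*>0$.

A set of diameter at most $F^*/k^2$ contains fewer than $k$ input points, since otherwise $k$ of them would have a distance sum below $F^*$. The ball of radius $F^*$ about $x$ can be covered by $Ck^{2d}$ such sets, so it contains at most $Ck^{2d+1}$ input points.

Hence $S$ lies among the $Ck^{2d+1}$ input points nearest to $x$, counting $x$ itself. Compute these neighborhoods for all input points by sorting. Apply Theorem 3.1 to each neighborhood, at a cost of $k^{O(\log k)}$, and return the best result. ∎
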